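\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=2.9cm]{geometry}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\Hess}{Hess}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bd}{\mathbf{d}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{center}
\large{\textbf{\uppercase{Local exact controllability of the cubic wave equation from any open subset of a closed manifold}}}
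\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
\textbf{Abstract.} We study the focusing or defocusing cubic wave equation on a closed Riemannian manifold of dimension at least two, with a control supported in a nonempty open set. We prove that any two small regular states can be joined exactly, in a time depending only on the manifold and on the open set. No geometric assumption is made: the Geometric Control Condition may fail, and geodesics may have conjugate points. In this generality, the statement is false for the linear equation, and false in the energy space. The control launches thin high-frequency beams, whose interactions act as a force at points far from the control region.

\section*{Introduction}

\paragraph{Setting and main results.}
Let $M$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $d \geq 2$, and let $\omega \subset M$ be open and nonempty. Write $\square = \partial_t^2 - \Delta$. Fix $\beta \in \R$ and $\kappa \in \R \setminus \{0\}$, and set $f(u) = \kappa u^3 - \beta u$. We consider real-valued solutions of
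\begin{equation}\tag{$\ast$}\label{eq_main}
\square u = f(u) + g \quad \text{in } (0,T) \times M, \qquad \supp g \subset [0,T] \times \omega.
\end{equation}
We write $u[t] = (u(t), \partial_t u(t))$ and $\mathcal{H}^s = H^s(M) \times H^{s-1}(M)$.

The pair $(\omega, T)$ satisfies the \emph{Geometric Control Condition} (GCC) if every geodesic of length $T$ meets $\omega$. This condition governs the exact controllability of linear waves \cite{BLR}. Local controllability of semilinear waves is usually deduced from that of the linearized equation, and so inherits it. In particular, both main theorems of Perrin \cite{Perrin} assume the GCC, and trapping geometries are left open there. We show that, for regular data, the nonlinearity removes the need for any geometric condition.

\begin{thm}[Local controllability from any open set]\label{thm_main}
There exists $T_0 = T_0(M, \omega)$ with the following property. For $k \in \mathbb{N}$, there exists $s = s(d,k)$ such that, for all $T \geq T_0$ and $\epsilon > 0$, there is $\delta_0 > 0$ for which the following holds. If $V_0, V_1 \in \mathcal{H}^s$ have norm at most $\delta_0$, then there exist a control $g \in C^k_{\mathrm{c}}((0,T) \times \omega)$, with $\Vert g \Vert_{C^k} \leq \epsilon$, and a solution $u \in C^{k+2}([0,T] \times M)$ of \textnormal{(\ref{eq_main})} such that
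\[u[0] = V_0 \quad \text{and} \quad u[T] = V_1.\]
\end{thm}

For instance, $M$ can be a round sphere and $\omega$ an arbitrarily small cap. Neither the nonlinearity nor the additional regularity can be dropped.

\begin{prop}\label{prop_negative}
Assume that $\beta > 0$ and that some geodesic of length $T$ avoids $\overline{\omega}$. Let $\mathcal{N}$ be the set of states which can be driven to zero at time $T$ by a control $g \in L^1((0,T), L^2(\omega))$.
\begin{enumerate}[label=(\roman*)]
\item For the linear equation ($\kappa = 0$), the set $\mathcal{N} \cap \mathcal{H}^s$ is meagre in $\mathcal{H}^s$, for every $s \geq 1$.
\item If $d = 3$ and $\kappa < 0$, then $\mathcal{N}$ is meagre in $\mathcal{H}^1$.
\end{enumerate}
\end{prop}

\begin{rem}
Theorem \ref{thm_main} is a result for small data. We do not treat large data, nor a boundary lying outside the control region. The values of $T_0$ and $s$ given by the proof are far from optimal.
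\end{rem}

\paragraph{Consequences.}
Consider a metric on $\R^d$ which is Euclidean outside a ball $B_0$, and controls acting outside $B_0$, as in \cite{Perrin}. Then any two small regular states can be joined in a fixed time, whatever the trapped set is. Indeed, embed a much larger ball in a torus, truncate the states, and apply Theorem \ref{thm_main} with a control region disjoint from $\overline{B_0}$. Call $u$ the solution. Let $\chi$ be a cutoff equal to $1$ on $B_0$ and supported where the states are unchanged, and let $\tilde{u}$ be a polynomial in $t$ joining the two states on $\R^d$. Then $\chi u + (1 - \chi) \tilde{u}$ joins them, and solves the free equation in $B_0$.

\paragraph{Connection with existing literature.}
For semilinear waves under the GCC or stronger conditions, local controllability goes back to \cite{Zuazua}, and large data are treated in \cite{DLZ}, \cite{DL} and \cite{JL13}. The closest statement to Theorem \ref{thm_main} is the local result of \cite{Perrin}, which holds in the energy space, near trajectories analytic in time, under the GCC. Recent works on the unique continuation properties used in this approach include \cite{LLoyola} and \cite{LLZ}.

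Without the GCC, linear waves are approximately controllable, at an exponential cost \cite{LLeautaud}. For semilinear waves, the closest work is that of Joly and Laurent \cite{JL20}, who prove stabilization in some weakly trapping geometries. Saturation methods in the spirit of \cite{AS} give approximate controllability by finitely many forces, which act on the whole manifold \cite{BDP}. We know of no published exact controllability result for (\ref{eq_main}) from an arbitrary open set.

Several ideas are borrowed. Moving far from a non-controllable linearization and coming back is Coron's return method \cite{Coron}. That three waves can create a fourth one in a new direction is due to Beals \cite{Beals}, and such interactions serve as artificial sources in inverse problems \cite{KLU}, \cite{FO}. We use Gaussian beam techniques \cite{Ralston} and weakly nonlinear geometric optics \cite{JMR}. Lemma \ref{lem_conversion} is a mode conversion of Landau--Zener type. Correcting errors by ever faster oscillations comes from Nash \cite{Nash} and convex integration \cite{DS}; see \cite{QZ} for an application to non-uniqueness for a semilinear wave equation.

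\paragraph{Outline of the article.}
Three almost parallel waves of frequency $N \gg \lambda$, carried by a short geodesic, produce through the cubic term a force of time frequency $\lambda$ concentrated near a chosen point. Many such forces together imitate a control acting on all of $M$. These waves must be created and removed. By Poincar\'e recurrence, a dense open set of points lies on geodesics going from $\omega$ to $\omega$. At such a point, a second interaction, which we call a relay, transfers a wave to those geodesics.

In Section 1, we choose the geodesics at random, so that no three of them meet by accident. In Section 2, we construct waves along them. In Section 3, we prove Theorem \ref{thm_main}, by correcting the errors at higher and higher frequencies. Each step also exerts an unwanted force, larger than the one it is designed to produce. This force is slow in time and can be corrected by the \emph{previous} step, so all steps are solved together by a fixed-point argument. Proposition \ref{prop_negative} is proved in the appendix.

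\paragraph{Notation.}
In exponents, $C$ is a constant depending only on $d$. The constants implied by $\lesssim$ may depend on $M, \omega, f, k, T$ and on the order of the derivatives or weights considered, but never on $\lambda$ or on the data. We write $\langle (\tau, \xi), (\tau', \xi') \rangle = \tau \tau' - \xi \cdot \xi'$. In any dimension, $\chi$ is a fixed smooth radial function, with values in $[0,1]$, equal to $1$ on the unit ball and supported in the ball of radius $2$.

\section{Preliminaries}

\subsection{Parameters and linear estimates}

Let $\lambda$ be a large parameter, and set
\[D = \lambda^{C_1}, \qquad R = D^{20d}, \qquad N = R^{C_2} = \lambda^b, \qquad \lambda_- = \lambda^{1/b}.\]
The integers $C_1$, and then $C_2$, are large and depend only on $d$. In particular, $b \geq 1000$, and each factor $R^C N^{-1/2}$ below is at most $N^{-1/3}$. Set $p_0 = 10 b$ and $p = 400 b$, and let $P$ be an integer, large in terms of $p$. Finally, set
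\[\delta = \lambda^{-\mu}, \qquad A = \delta^{1/300}, \qquad K = (b+1)\mu,\]
where the integer $\mu = \mu(d,k)$ is so large that $N^{k+3}$, and each factor $N^{Cp}$ below, is at most $A^{-1/10}$.

We use two sequences of weights,
\[\m_j = \lambda^{\min(j,K)} \lambda^{2(j-K)_+}, \qquad \m_j^- = \lambda_-^{\min(j,K)} \lambda^{2(j-K)_+}.\]
Both satisfy $\m_i \m_j \leq \m_{i+j}$ and $\m_j \leq \m_{j+1} \leq \lambda^2 \m_j$. For a function of $(t,x)$, we write $a \in \cI(\epsilon)$ if $\Vert a \Vert_{C^j} \lesssim \epsilon \m_j$ for all $j$, and $a \in \cI^-(\epsilon)$ if this holds with $\m_j^-$. The results of Sections 1 and 2 hold with either sequence.

Consider $\bu \in \cI(1)$ on a time interval, and set
\[L = \square - f'(\bu), \qquad \NL(w) = 3 \kappa \bu w^2 + \kappa w^3.\]

\begin{lem}\label{lem_linear}
Assume that $La = G$. The following bounds are uniform in $t$, and are understood for all $i, l \geq 0$.
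\begin{enumerate}[label=(\roman*)]
\item If $G \in \cI(\epsilon)$ and $a[t] = 0$ for some $t$, then $a \in \cI(\lambda^C \epsilon)$.
\item Assume that $a$ vanishes near one end of the interval. If $\Vert \partial_t^i G \Vert_{H^l} \lesssim \epsilon \m_i \Lambda^l$, with $\Lambda \geq \lambda^2$, then $a$ satisfies the same bound. If $\Vert \partial_t^i G \Vert_{H^{-d-1}} \lesssim \epsilon \m_i$, then $\Vert \partial_t^i a \Vert_{H^{-d-1}} \lesssim \lambda^C \epsilon \m_i$.
\item If $G \in \cI(\epsilon)$ and $\Vert \partial_t^i a \Vert_{H^{-d-1}} \lesssim \epsilon \m_i$, then $a \in \cI(\lambda^C \epsilon)$.
\end{enumerate}
\end{lem}

\begin{proof}
The free propagators commute with $\partial_t$ and $\Delta$. The Duhamel formula, the Leibniz rule, Gronwall's lemma and an induction on $i + l$ give the first part of \emph{(ii)}. For the second part, use the norm $\Vert (1 - \lambda^{-4} \Delta)^{-(d+1)/2} \cdot \Vert_{L^2}$, for which multiplication by $\partial_t^i f'(\bu)$ has norm $\lesssim \m_i$.

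In \emph{(i)}, the same argument gives $\Vert a \Vert_{H^l} + \Vert \partial_t a \Vert_{H^l} \lesssim \epsilon \m_l$. The equation then gives $\Vert \partial_t^i a \Vert_{H^l} \lesssim \epsilon \m_{i+l}$, and the Sobolev embedding costs $\lambda^{2d}$.

For \emph{(iii)}, write $\Delta a = \partial_t^2 a - f'(\bu) a - G$. A bounded number of applications of elliptic regularity gives $\Vert \partial_t^i a \Vert_{H^1} \lesssim \lambda^C \epsilon \m_i$. From there, an induction from $l$ to $l + 2$ gives $\Vert \partial_t^i a \Vert_{H^l} \lesssim \lambda^C \epsilon \m_{i+l}$ with no further loss.
\end{proof}

\subsection{Geodesics and relays}

Geodesics have unit speed. Along a geodesic, we use Fermi coordinates $(s, x')$, with $x' \in \R^{d-1}$. The metric is then Euclidean up to $O(|x'|^2)$, and $|\nabla s|^2 = 1 + \mathcal{K}(s) x' \cdot x' + O(|x'|^3)$, where $\mathcal{K}$ is the curvature matrix. Fix $\ell > 0$ so small that $10 \ell$ is less than the injectivity radius, that every point is at distance more than $10\ell$ from some point of $\omega$, and that the solutions of
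\begin{equation}\label{eq_riccati}
\Gamma' + \Gamma^2 + \mathcal{K} = 0, \qquad \Vert \Gamma(0) \Vert \leq 1,
\end{equation}
satisfy $\Vert \Gamma \Vert \leq 2$ for $|s| \leq 4 \ell$. We also take $\ell \leq 1/10$.

Call a unit vector \emph{good} if its geodesic $\gamma$ satisfies, for some $a_-, a_+ > 10 \ell$,
\[\gamma(-a_-) \in \omega, \qquad \gamma(a_+) \in \omega, \qquad \gamma(s) \neq \gamma(-s) \ \text{ for } 0 < s \leq \min(a_-, a_+).\]

\begin{lem}\label{lem_good}
The good vectors form an open set, whose projection $\Omega \subset M$ is dense.
\end{lem}

\begin{proof}
Openness is clear, since $\gamma(s) \neq \gamma(-s)$ is automatic for $0 < s \leq \ell$. Fix $y \in M$. Let $\gamma$ be a minimizing geodesic of length more than $10\ell$, from a point of $\omega$ to $y = \gamma(0)$. Choose $a_- > 10 \ell$ slightly smaller than its length, so that $\gamma(-a_-) \in \omega$.

Suppose that $\gamma(s) = \gamma(-s)$ with $0 < s \leq a_-$. Replacing $\gamma|_{[-s,0]}$ by $\gamma|_{[0,s]}$, run backwards, gives another minimizing path, which must be smooth. Thus $\gamma'(s) = -\gamma'(-s)$, which forces $\gamma'(0) = 0$, a contradiction.

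Hence $\gamma'(0)$ belongs to the open set of vectors such that $\gamma(-a_-) \in \omega$ and $\gamma(s) \neq \gamma(-s)$ for $0 < s \leq a_-$. By Poincar\'e recurrence, almost every vector of this set returns to it at arbitrarily large times, and is therefore good.
\end{proof}

\begin{defn}
Let $\theta_0$ be a unit vector at $y$. A \emph{relay} at $(y, \theta_0)$ consists of three geodesic segments $\gamma_1, \gamma_2, \gamma_3$, with $\gamma_i(0) = y$ and $\gamma_i'(0) = \theta_i$, and of three nonzero reals $\nu_1, \nu_2, \nu_3$, with the following properties. Set $\xi_0 = (1, -\theta_0)$ and $\xi_i = \nu_i (1, -\theta_i)$.
\begin{enumerate}[label=(R\arabic*)]
\item One has $\xi_1 + \xi_2 + \xi_3 = \xi_0$, and no two of $\theta_0, \dots, \theta_3$ are parallel.
\item If $|n_i| \leq P^2$ are integers and $\sum n_i \xi_i$ is null, then three of the numbers $-n_0, n_1, n_2, n_3$ are equal.
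\item The ends of each $\gamma_i$ lie in $\omega$, at parameters $|s| > 10 \ell$. Whenever these quantities are defined, $\gamma_1'(s) \neq -\gamma_3'(s)$, and $\gamma_2(s) \notin \{\gamma_1(s), \gamma_3(s)\}$ if $s \neq 0$.
\end{enumerate}
The point $y$ is the \emph{vertex} of the relay.
\end{defn}

\begin{lem}\label{lem_relay}
If $y \in \Omega$, there is a relay at $(y, \theta_0)$. It persists when $(y, \theta_0, \theta_1, \theta_2)$ is perturbed with $\nu_2$ fixed, and the map $\theta_1 \mapsto \theta_3$ is then a local diffeomorphism.
\end{lem}

\begin{proof}
Take a good vector $\theta_1 \neq \pm \theta_0$, and $\theta_2 \neq -\theta_1$ close to $-\theta_1$. For $\nu_2 \neq 0$, the covector $\zeta = \xi_0 - \xi_2$ is not null. Define $\nu_1$ by $2 \langle \zeta, \xi_1 \rangle = \langle \zeta, \zeta \rangle$. Then $\xi_3 = \zeta - \xi_1$ is null, and $-\xi_3$ is the Lorentz reflection of $\xi_1$ in $\zeta^\perp$. This reflection is a diffeomorphism of the sphere of null directions.

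Let $\nu_2$ approach the nonzero value for which $\langle \zeta, (1, -\theta_1) \rangle = 0$. Then $|\nu_1| \to \infty$ and $\theta_3 \to \theta_1$, while $\theta_3 \neq \theta_1$ because $\zeta$ is not null. This gives (R1), and (R3) follows from the goodness of $\theta_1$.

Write $s_{ij} = \langle \xi_i, \xi_j \rangle$. Since $|s_{01}/s_{02}| \to \infty$, we can choose $\nu_2$ such that this ratio is irrational. As $\xi_3$ is null, $s_{12} = s_{01} + s_{02}$. Thus $a_0 \xi_0 + a_1 \xi_1 + a_2 \xi_2$, with integer coefficients, is null if and only if $a_1(a_0 + a_2) = a_2(a_0 + a_1) = 0$. This is (R2). All the conditions are stable under perturbation.
\end{proof}

\subsection{A network of beams}

A \emph{beam} $\alpha$ consists of a geodesic segment $\gamma_\alpha : [s_\alpha^-, s_\alpha^+] \to M$, an interval $I_\alpha$ and a frequency $\nu_\alpha \neq 0$. Its \emph{strip} is the set $\{(t, \gamma_\alpha(s)) : t - s \in I_\alpha\}$. We write $d_\alpha(t,x)$ for the distance to the strip.

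Fix a time $t_0$ and a small $\tau > 0$. Partition $M$ into cells $Q_j$ of diameter $\lesssim D^{-1}$ and volume comparable to $D^{-d}$. A \emph{network} consists of the following beams.
\begin{itemize}
\item For each cell, a \emph{short beam} $\gamma : [-\ell, \ell] \to M$, with $\gamma(0) = x_j \in Q_j$, with interval $[t_0 - \tau, t_0 + \tau]$ and with frequency $1$.
\item For each short beam $\gamma$, each side $\pm$, each harmonic $m \in \{1, \dots, 4 p_0\}$ and each type in $\{0,1\}$, a relay $c$ at $(\gamma(s_c), \gamma'(s_c))$, with $4 \tau \leq \pm s_c \leq \ell/2$. Its three geodesics are \emph{long beams}, denoted by $c1, c2, c3$, with frequencies $m\nu_1, m\nu_2, m\nu_3$. The \emph{pump beams} $c1, c2$ have interval $t_0 + s_c + [-3\tau, 3\tau]$. The \emph{signal beam} $c3$ has interval $t_0 + s_c + [-\tau, \tau]$.
\end{itemize}
The \emph{four beams of $c$} are $c1, c2, c3$ and the short beam $\gamma$. We write $y_c$ for the vertex. There are $\lesssim D^d$ beams in all. Set $\varrho_1 = D^{-4d}$ and $\varrho_2 = D^{-17d}$.

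\begin{lem}\label{lem_network}
There exist $\mathsf{T}, \tau > 0$ and a compact family of relays, depending only on $M$ and $\omega$, such that for large $D$ there is a network, built from this family and contained in $\{|t - t_0| < \mathsf{T} - 3\}$, with the following properties.
\begin{enumerate}[label=\textnormal{(N\arabic*)}]
\item If two strips come within $\varrho_2$ of a point, their directions there make an angle between $\varrho_1$ and $\pi - \varrho_1$.
\item If three strips come within $\varrho_2$ of $(t,x)$, they are among the four beams of one relay $c$, and $\dist(x, y_c)$ is $\lesssim$ the sum of their distances to $(t,x)$.
\end{enumerate}
\end{lem}

Note a consequence of (N1). For two beams $\alpha \neq \alpha'$, there is a set $\mathcal{Z} \subset M$ of $\lesssim \varrho_1^{-2}$ points such that
\begin{equation}\label{eq_crossing}
d_\alpha + d_{\alpha'} \leq \varrho_2 \quad \Longrightarrow \quad \dist(x, \mathcal{Z}) \lesssim \varrho_1^{-1} (d_\alpha + d_{\alpha'}).
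\end{equation}
To see this, cut both geodesics into pieces of length a small multiple of $\varrho_1$, and take a closest point for each pair of pieces.

\begin{proof}
Fix $x \in M$. As $\Omega$ is open and dense, so is the set of directions $\theta$ such that $\exp_x(s\theta) \in \Omega$ for some $0 < s < \ell/2$. Hence some geodesic through $x$ meets $\Omega$ on both sides of $x$ within distance $\ell/2$. Choose a relay at each of these two points. This configuration persists when $x$, $\theta$, $s_c$, $\theta_1$, $\theta_2$ vary in small closed balls. By compactness, finitely many such families suffice, and for large $D$ each cell is covered by one of them. This determines $\mathsf{T}$.

For small $\tau$, properties (N1) and (N2) hold among the four beams of a relay. Indeed, by (R3) and the bound on the injectivity radius, the short beam meets the long ones only at the vertex, and $c2$ meets $c1$ and $c3$ only there. The tangent vectors of $c1$ and $c3$ at nearly equal parameters are neither equal nor opposite.

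Now choose $x_j \in Q_j$ and $\theta$, and then the data $(s_c, \theta_1, \theta_2)$ of each relay, independently and uniformly in their ranges. We claim that, for $z \in M$ and $\varrho > 0$,
\begin{equation}\label{eq_dispersion}
\mathbb{P}\big( \dist(\gamma_\alpha(s), z) \leq \varrho \text{ for some } |s| \leq 3 \mathsf{T} \big) \lesssim D^d \varrho,
\end{equation}
and that for a long beam this holds conditionally on all the short beams and all the other relays. The initial vectors of such geodesics lie within $O(\varrho)$ of the flow-out of the sphere $S_z M$ for a bounded time. This set is covered by $O(\varrho^{-d})$ balls of radius $\varrho$ in $SM$. For a short beam, the initial vector has density $\lesssim D^d$ in $SM$, and (\ref{eq_dispersion}) follows. For a long beam, by Lemma \ref{lem_relay}, the initial vector has bounded density in a $d$-dimensional manifold of vectors based on the short beam and transversal to it. Its flow-out for a short time is an embedded manifold of dimension $d+1$, which each of the balls meets in measure $O(\varrho^{d+1})$. The event is essentially invariant under the flow, so its probability is $O(\varrho)$.

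Consider two or three beams which are not among the four beams of one relay. One of them satisfies (\ref{eq_dispersion}) conditionally on the others. Indeed, take a long beam which is the only long beam of its relay in the collection; if there is none, take a short beam, which is then independent of the others.

If two beams violate (N1), then each of them, once extended, passes within $O(\varrho_1)$ of the base point of the other. So (N1) fails with probability $\lesssim D^{3d} \varrho_1$. If (N1) holds and three beams violate (N2), then by (\ref{eq_crossing}) one of them passes within $O(\varrho_2/\varrho_1)$ of one of $O(\varrho_1^{-2})$ points determined by the other two. This has probability $\lesssim D^{4d} \varrho_2 \varrho_1^{-3}$. Both bounds are $O(D^{-d})$.
\end{proof}

\section{Waves along the network}

In this section, we work in $\{|t - t_0| \leq \mathsf{T} - 1\}$. The \emph{core} is the region $\{|t - t_0| \leq 2\ell\}$.

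\subsection{Phases and amplitudes}

The \emph{tube} of a beam $\alpha$ is the set where $s \in [s_\alpha^-, s_\alpha^+]$, $|x'| \leq \tau$, and $y = t - s$ is within $\tau$ of $I_\alpha$. For small $\tau$, it is embedded in spacetime, with coordinates $(s, y, x')$. The short tubes lie in the core. A long tube meets the core only where $|s| \leq 3 \ell$, and its ends $\{|s - s_\alpha^\pm| \leq \tau\}$ lie over a fixed compact subset of $\omega$. Set
\[\phi_\alpha = t - s - \tfrac{1}{2} \Gamma_\alpha(s) x' \cdot x',\]
where $\Gamma_\alpha$ is real, symmetric, uniformly smooth, and solves (\ref{eq_riccati}) for $|s| \leq 3 \ell$. We take $\Gamma_\alpha(0) = 0$, except on the beams $c1$. There, we choose $\Gamma_\alpha(0)$ such that $|\Hess \phi_{c1}(\theta_0, \theta_3)| \gtrsim 1$ at the vertex, which is possible by (R1).

A \emph{label} is a family $\bn = (n_\alpha)$ of integers bounded by $P$. It \emph{involves} $\alpha$ if $n_\alpha \neq 0$. Write $\phi_\bn = \sum n_\alpha \nu_\alpha \phi_\alpha$, and $e_\alpha$ for the basis labels. If $c$ is a relay of harmonic $m$ on the short beam $\alpha$, set
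\[\mathbf{r}_c = e_{c1} + e_{c2} + e_{c3} - m e_\alpha, \qquad \Theta_c = \phi_{\mathbf{r}_c}.\]
By (R1), $\Theta_c$ does not depend on $t$ and is critical at $y_c$. By the choice of the matrices $\Gamma_\alpha$,
\begin{equation}\label{eq_nondeg}
|\Hess \Theta_c (\theta_0, \theta_3)| \gtrsim 1 \quad \text{at } y_c.
\end{equation}

\begin{defn}
A \emph{term} of label $\bn$, index $\rho \in [R, R^2]$ and size $\epsilon$ is a function $e^{iN\phi_\bn} a$, where $a$ is smooth, is supported in the tubes of all the beams involved in $\bn$, and satisfies, for all $i, l, r$,
\begin{equation}\label{eq_class}
|\partial_t^i \nabla^l a| \lesssim \epsilon \, \m_i \, \big(\rho_* \sqrt{N}\big)^l \prod_{n_\alpha \neq 0} \big( 1 + \sqrt{N} d_\alpha / \rho_\alpha \big)^{-r}.
\end{equation}
Outside the core, $\rho_* = \rho_\alpha = R^3$. In the core, $\rho_* = \rho$, with $\rho_\alpha = R^3$ for pump beams and $\rho_\alpha = \rho$ for short beams and signal beams.

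A term is \emph{negligible} if it has size $N^{-2\mu}$. It is \emph{localized} if (\ref{eq_class}) holds with the additional factor $(1 + \sqrt{N} \dist(x, \mathcal{Z})/R^4)^{-r}$, for a set $\mathcal{Z}$ of at most $R$ points.
\end{defn}

In a product of terms, labels add and sizes multiply. By (\ref{eq_crossing}), the product is localized as soon as the labels of the factors involve two different beams. Only the weights $\m_i$ appear in the time derivatives of $a$, and all the operations below preserve this feature. They also commute with complex conjugation.

\subsection{An approximate inverse}

Fix a smooth partition of unity $\vartheta_+(t) + \vartheta_-(t) = 1$, with $\vartheta_\pm = 0$ for $\pm(t - t_0) \leq -\tau$. We solve forward in time for $\vartheta_+ G$, and backward for $\vartheta_- G$. Thus the solution in the core only depends on the source in the core.

\paragraph{Label zero.}
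If $G$ has label $0$ and size $\epsilon$, let $\cS G$ be the exact solution of $L \cS G = G$ obtained in this way. By Lemma \ref{lem_linear}-\emph{(ii)} and the Sobolev embedding, it is a term of label $0$, with the same index, and of size $N^d \epsilon$.

\paragraph{Labels involving one beam.}
Consider $\bn = m e_\alpha$ with $m \neq 0$, and set $\nu = N m \nu_\alpha$. In the coordinates $(s, y, x')$, one has $e^{-i\nu\phi_\alpha} L e^{i\nu\phi_\alpha} = P_\nu + \mathcal{R}$, with
\begin{align*}
P_\nu &= 2i\nu \big( \partial_s + \Gamma x' \cdot \partial_{x'} + \tfrac{1}{2} \operatorname{tr} \Gamma \big) - \Delta_{x'} + \nu^2 (\Gamma' + \Gamma^2 + \mathcal{K}) x' \cdot x', \\
\mathcal{R} &= (2 \partial_y - \partial_s) \partial_s + \nu^2 O(|x'|^3) + \nu O(|x'|^2) \partial + \nu O(|x'|) + O(|x'|^2) \partial^2 + O(|x'|) \partial - f'(\bu).
\end{align*}
Let $U(s, s')$ be the unitary propagator on $L^2(\R^{d-1})$ of the Schr\"odinger equation $P_\nu a = 0$. Let $\psi_\pm(s)$ be equal to $1$ for $\pm(s - s_\alpha^\pm) \geq -\tau/2$ and to $0$ for $\pm(s - s_\alpha^\pm) \leq -\tau$. For a profile $z(y, x')$, define the \emph{exit term}
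\[\mathcal{J}^\pm z = 2 i \nu \, \psi_\pm'(s) \, e^{i\nu\phi_\alpha} \, U(s, s_\alpha^\pm) z.\]
The size and index of $z$ refer to (\ref{eq_class}) at $s = s_\alpha^\pm$. Amplitudes are always truncated to $|x'| \leq \tau$, which causes negligible errors. On a long beam, exit terms are supported in $\omega$, and will form the control.

\begin{lem}\label{lem_beam}
Let $G$ be a term of label $m e_\alpha$ and size $\epsilon$. There exist a term $\cS G$, with the same label and index, and \emph{exit data} $z^\pm$, such that
\[L \cS G = G - \mathcal{J}^+ z^+ - \mathcal{J}^- z^- + \text{negligible}.\]
They have size $R^C N^{-1} \epsilon$, and size $R^C N^{-3/2} \epsilon$ if $G$ is localized. Up to errors which are smaller by a factor $R^C N^{-1/2}$, they are given by \textnormal{(\ref{eq_duhamel})} below.
\end{lem}

\begin{proof}
Identify $G$ with its amplitude. At fixed $y$, set
\begin{equation}\label{eq_duhamel}
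a_\pm(s) = \frac{1}{2i\nu} \int_{s_\alpha^\mp}^s U(s, s') (\vartheta_\pm G)(s') \, \mathrm{d}s', \quad z^\pm = a_\pm(s_\alpha^\pm), \quad a = \sum_\pm \big( a_\pm - \psi_\pm U(s, s_\alpha^\pm) z^\pm \big).
\end{equation}
Then $a$ is supported in $[s_\alpha^-, s_\alpha^+]$, and $P_\nu a$ is $G$ minus the two exit terms.

The propagator commutes with $\partial_y = \partial_t$. Since its Hamiltonian is quadratic, it conjugates $x'$ and $\nu^{-1} \partial_{x'}$ to linear combinations of these operators, with bounded coefficients. Where (\ref{eq_riccati}) holds, it conjugates $\partial_{x'}$ to a combination of the $\partial_{x'}$ alone. Hence it preserves the $L^2_{x'}$ versions of the bounds (\ref{eq_class}), both in the core and outside it. Passing between $L^2_{x'}$ and $L^\infty_{x'}$ costs $R^C$. The integral in $s'$ gains a factor $R^C N^{-1/2}$ if $G$ is localized. Derivatives in $s$ are estimated from the equation, which shows that $\partial_s a$ is the sum of $G/(2i\nu)$ and of an amplitude whose size is $R^C$ times that of $a$. This proves the stated bounds for $a$.

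In $\mathcal{R}$, each factor $x'$ counts for $R^3 N^{-1/2}$ and each derivative for $R^3 N^{1/2}$. With the information on $\partial_s a$, this shows that $\mathcal{R} a$ has size $R^C N^{-1/2} \epsilon$. If $G$ is localized, then $\mathcal{R} a$ is the sum of a localized term of that size and of a term of size $R^C N^{-1} \epsilon$. We repeat the construction with the source $-\mathcal{R} a$, and so on, until the remainder is negligible.
\end{proof}

Given a profile $z_0$ at $s = 0$, the associated \emph{free wave} is the term with amplitude $(1 - \psi_+ - \psi_-) U(s, 0) z_0$, corrected by applying $-\cS$ to its remainder $\mathcal{R}$. The correction is smaller by a factor $R^C N^{-1/2}$. The image of a free wave by $L$ consists of two exit terms and of a negligible term.

\paragraph{Labels involving several beams.}
Call a label \emph{resonant} if it has the form $j \mathbf{r}_c + j' e_\alpha$, where $j \neq 0$, $j' \in \mathbb{Z}$, and $\alpha$ is one of the four beams of $c$. Fix a small $\epsilon_0 > 0$, to be chosen in terms of $d$ and $k$.

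\begin{lem}\label{lem_several}
Let $G$ be a term of size $\epsilon$ and index $\rho$, whose label involves at least two beams. Then
\[G = L w + G' + \text{negligible},\]
where $w$ has the same label as $G$, and size $R^C N^{-3/2} \epsilon$. If the label is not resonant, then $G' = 0$. If it is $j \mathbf{r}_c + j' e_\alpha$, then $G'$ is a term of label $j' e_\alpha$, size $\epsilon$ and index $\rho' = \rho R^{\epsilon_0}$, localized at $y_c$.
\end{lem}

\begin{proof}
The function $q = \langle \mathrm{d}\phi_\bn, \mathrm{d}\phi_\bn \rangle$ is locally independent of $t$, and
\[e^{-iN\phi_\bn} L ( e^{iN\phi_\bn} a ) = - N^2 q a + iN \big( 2 \langle \mathrm{d}\phi_\bn, \mathrm{d}a \rangle + a \square \phi_\bn \big) + L a.\]
Given $q_0 \geq N^{-1/2}$, we solve for the part $(1 - \chi(q/q_0)) G$ by dividing by $-N^2 q$ and iterating. The first approximation has size $\epsilon / (N^2 q_0)$, and each iteration gains a factor $\rho_* / (\sqrt{N} q_0)$.

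Up to a negligible term, $G$ is supported within $N^{-1/4}$ of all the strips involved. If there are two of them, then $|q| \gtrsim \varrho_1^2$ there, by (N1). If there are more, then by (N2) they belong to one relay, and we are near its vertex, in the core. By (R2), either $|q| \gtrsim 1$ there, or the label is resonant. In the non-resonant cases, take $q_0 = 1/R$. The remaining part $\chi(q/q_0) G$ is negligible.

In the resonant case, take $q_0 = \rho' / \sqrt{N}$, so that each iteration gains $R^{-\epsilon_0}$, and set $G' = \chi(q/q_0) G$. Use normal coordinates $x$ at $y_c$. We claim that the amplitude of $G'$ decays to all orders in $\sqrt{N} |x| / \rho'$. This is clear if the label involves both the short beam and the signal beam. Otherwise, it involves exactly one of them, and $\alpha$ is the other one. Then $q$ is a nonzero multiple of $\Hess \Theta_c(\theta_\alpha, x)$, up to $O(|x|^2)$, where $\theta_\alpha \in \{\theta_0, \theta_3\}$ is the direction of $\alpha$. By (\ref{eq_nondeg}), $q$ vanishes exactly to first order along the beam which is involved, and the claim follows.

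In the same way, $G'$ decays away from the times $t_0 + s_c + [-\tau, \tau]$. Since $\nabla \Theta_c = O(|x|)$, the factor $e^{ijN\Theta_c}$ can now be included in the amplitude. After a truncation to the tube of $\alpha$, this gives a term of label $j' e_\alpha$ and index $\rho'$.
\end{proof}

For such labels, we set $\cS G = w + \cS G'$. We say that the second term has been \emph{relabelled at $c$}.

\subsection{Conversion at a relay}

Let $c$ be a relay of harmonic $m$, on the side $\pm$ of the short beam $\alpha$. For $i = 1, 2$, let $W_{ci}$ be the free wave of label $e_{ci}$ and profile $\vartheta(y) \chi(\sqrt{N} x' / R^3)$, where $\vartheta$ is a fixed cutoff, supported in $I_{ci}$ and equal to $1$ on $t_0 + s_c + [-2\tau, 2\tau]$.

\begin{lem}\label{lem_conversion}
Let $z$ be an exit datum of label $m e_\alpha$, on the side $\pm$, of size $\epsilon$ and index $\rho$. There is a free wave $H$ of label $e_{c3}$, size $R^C N^{3/2} \epsilon$ and index $\rho$, linear in $z$, with the following property. Up to errors of size $R^C N^{-1/2} \epsilon$, the relabelled part of $\cS(6 \kappa W_{c1} W_{c2} H)$ has exit datum $z$ on the side $\pm$ and $0$ on the other side, and its amplitude for $|s - s_c| \geq R^3 N^{-1/2}$ is
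\[\mathbf{1}_{\pm(s - s_c) > 0} \, (1 - \psi_\pm) \, U(s, s_\alpha^\pm) z.\]
\end{lem}

\begin{proof}
Use the variable $X = \sqrt{N} x$, in normal coordinates at $y_c$. Write the profile of $H$ as a function $\mathsf{h}(t, X)$, constant in the direction $\theta_3$. The source $G'$ of Lemma \ref{lem_several} is negligible for $|X| \geq R^3/2$, and lies where $\vartheta_\pm = 1$. On this region, up to relative errors $R^C N^{-1/2}$, the following holds. The amplitudes of the pumps are $1$, the amplitude of $H$ is $\mathsf{h}$, the propagator is the identity, and $N \Theta_c$ is a constant plus the quadratic form $Q(X) = \frac{1}{2} \Hess \Theta_c(X, X)$. Moreover, $\sqrt{N} q = 2 m \, \theta_0 \cdot \nabla Q$, up to a similar error.

By (\ref{eq_duhamel}), the amplitude $a_\pm$ therefore vanishes before the vertex, and beyond it equals $U(s, s_c)$ applied to
\[c_0 N^{-3/2} \int_\R e^{iQ(X + u\theta_0)} \, \mathsf{h}(t, X + u \theta_0) \, \chi\Big( \frac{2m}{\rho'} \, \partial_u Q(X + u\theta_0) \Big) \, \mathrm{d}u, \qquad X \perp \theta_0,\]
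where $|c_0| = 3|\kappa|/m$. The cutoff can be removed, because each integration by parts in $u$ outside it gains $\rho/\rho'$.

Write $X = u \theta_0 + u' \theta_3 + X''$, with $X'' \perp \theta_0, \theta_3$. Then $\mathsf{h}$ is a function of $(u, X'')$, the integral is a function of $(u', X'')$, and
\[Q = Q_1(u', X'') + Q_2(u, X'') + c_1 u u', \qquad |c_1| \gtrsim 1,\]
by (\ref{eq_nondeg}). So the integral is a partial Fourier transform, composed with multiplications by $e^{iQ_1}$ and $e^{iQ_2}$. This operator and its inverse preserve the bounds (\ref{eq_class}), up to $R^C$. We choose $\mathsf{h}$ so that the result is $U(s_c, s_\alpha^\pm) z$.
\end{proof}

\section{Local controllability from any open set}

Set $T_0 = 4 \mathsf{T}$, and consider $T \geq T_0$. We work on $\mathcal{X} = [-1, T+1] \times M$, with the two disjoint \emph{windows} $\mathcal{Y}_1 = (0, 2\mathsf{T}) \times M$ and $\mathcal{Y}_2 = (2\mathsf{T}, 4\mathsf{T}) \times M$. Write
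\[\Vert a \Vert_{\lambda, \mathcal{Y}} = \max_{j \leq K} \lambda^{-j} \Vert a \Vert_{W^{j,\infty}(\mathcal{Y})}, \qquad \Vert a \Vert_\lambda = \Vert a \Vert_{\lambda, \mathcal{X}}.\]

\subsection{One step of the construction}

\begin{prop}\label{prop_step}
Let $\lambda$ be large and $i \in \{1,2\}$. Consider $v, r \in W^{K,\infty}(\mathcal{X})$ such that
\[\Vert v \Vert_\lambda \leq 1, \qquad \Vert v \Vert_{\lambda_-, \mathcal{Y}_i} \leq 1, \qquad \Vert r \Vert_\lambda \leq \lambda^{-\mu}.\]
There exist smooth functions $w, g$ and functions $r^-, r^0, r^+$, depending continuously on $(v,r)$ for the uniform norm, such that
\begin{gather}
\square w - f(v + w) + f(v) = g + r - r^- - r^0 - r^+, \qquad w[-1] = w[T+1] = 0, \label{eq_step} \\
\Vert r^- \Vert_{\lambda_-} \leq \tfrac{1}{4} \lambda_-^{-\mu}, \qquad \Vert r^0 \Vert_\lambda \leq \tfrac{1}{4} \lambda^{-\mu}, \qquad \Vert r^+ \Vert_N \leq \tfrac{1}{4} N^{-\mu}, \label{eq_errors} \\
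\Vert w \Vert_N + \Vert w \Vert_{\lambda, \mathcal{Y}_{3-i}} + \Vert w \Vert_{C^{k+2}} + \Vert g \Vert_{C^k} \leq \lambda^{-1}. \label{eq_small}
\end{gather}
The function $g$ is supported in a fixed compact subset of $(0,T) \times \omega$. If $v = 0$, then $r^- = 0$.
\end{prop}

\begin{proof}
Let $t_0$ be the center of $\mathcal{Y}_i$, and fix a network as in Lemma \ref{lem_network}. We split the proof into five steps.

\paragraph{Step 1: the force to be produced.}
Let $S$ be a smoothing operator at scale $\lambda^{-2}$. It is defined by an extension in time, followed by convolution in charts with a compactly supported kernel whose moments of order $1$ to $K$ vanish. Set $\bu = Sv$. The usual estimates give $\bu \in \cI(1)$ and $Sr \in \cI(\delta)$ on $\mathcal{X}$, and
\begin{equation}\label{eq_tails}
\Vert v - \bu \Vert_N + \Vert r - Sr \Vert_N \lesssim \lambda^{-K} = \delta^{b+1}.
\end{equation}
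As $S$ is local, $\bu \in \cI^-(1)$ on $\{|t - t_0| \leq \mathsf{T} - 1\}$.

Let $h^+$ and $h^-$ solve $L h^\pm = Sr$, with $h^+[-1] = 0$ and $h^-[T+1] = 0$. Glue them with a cutoff in time into a function $h$, equal to $h^+$ for $t \leq t_0 - \tau/2$ and to $h^-$ for $t \geq t_0 + \tau/2$. By Lemma \ref{lem_linear}-\emph{(i)},
\[L h = Sr + F, \qquad h, F \in \cI(\lambda^C \delta), \qquad \supp F \subset \{|t - t_0| \leq \tau/2\}.\]
The function $F$ is a control acting on all of $M$. We shall produce it with the cubic term.

\paragraph{Step 2: a perturbation series.}
Set $\eta_n = \sqrt{24 n}$ and $E_n = e^{i \eta_n \sqrt{N} x_1'}$, for integers $0 \leq n < D$. Set $c_0 = 1$ and $c_n = 2(1 - n/D)$ for $n \geq 1$. On the short beam $\alpha$ through $x_j$, let $Z_1, Z_3, Z_4$ be the free waves of labels $e_\alpha, 3e_\alpha, 4e_\alpha$, whose profiles are $\chi(\sqrt{N} x'/R)$ times, respectively,
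\[\delta^{1/5} \vartheta(y), \qquad \delta^{1/5} \vartheta(y) \sum_n E_n, \qquad \frac{|Q_j| \, F(y, x_j)}{24 \pi \kappa \, \delta^{2/5} (R/\sqrt{N})^{d-1} \int \chi^3} \sum_n c_n E_n.\]
Here $\vartheta$ is supported in $I_\alpha$ and equals $1$ for $|y - t_0| \leq \tau/2$. The waves $Z_1, Z_3$ have size $R^C \delta^{1/5}$, and $Z_4$ has size $R^C B$, where $B = N^{(d-1)/2} \delta^{3/5}$.

The following terms, and the conjugates of those with nonzero label, are called \emph{leaves}. Each has a \emph{degree} $\bd = (d_1, d_2, d_3)$, and we write $|\bd| = d_1 + d_2 + d_3$.
\begin{itemize}
\item The \emph{pumps} $A W_{c1}$ and $A W_{c2}$, of degree $0$.
\item The waves $Z_1$ and $Z_3$, of degree $(1,0,0)$, and $Z_4$, of degree $(0,1,0)$.
\item The functions $h$ and $-\cS F$, of label $0$ and degree $(0,0,1)$.
\item The \emph{signals}, which are free waves on the signal beams, chosen in Step 3.
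\end{itemize}
A \emph{tree} is a leaf, or one of the (at most two) terms of $\cS(3 \kappa \bu T_1 T_2)$ or of $\cS(\kappa T_1 T_2 T_3)$, where the $T_i$ are trees. Each such product is a \emph{node}, with \emph{children} $T_i$, and the last one is the \emph{root}. The degree of a tree is the sum of the degrees of its leaves. Let $\tilde{w}$ be the sum of all the trees with at most $p$ leaves and with $|\bd| \leq p_0$. It is real. Only boundedly many operations occur in a tree, so its label is bounded by $P$.

Each node costs at most $N^d$, and there are at most $R$ choices for each leaf. Hence we have the \emph{crude bound}: a sum of trees has size at most $A^{-1/10}$ times the largest product of the sizes of their leaves.

The \emph{charge} of a label on a short beam $\alpha$ is $n_\alpha + \sum m_c n_{c3}$, where the sum runs over the relays $c$ on $\alpha$, of harmonics $m_c$. It is additive, and unchanged by relabelling. The pumps have no charge. Since $\mathbf{r}_c$ has equal entries on $c1, c2, c3$, we also have the following rule:
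\begin{equation}\label{eq_rule}
\begin{minipage}{0.86\textwidth}
if the label of a tree involves no long beam, then for each relay $c$, the labels of its leaves have the same total on $c1$, on $c2$ and on $c3$. If this total is not zero, then some node is relabelled at $c$.
\end{minipage}
\end{equation}

Call a tree \emph{unmodulated} if $d_2 = d_3 = 0$. Such trees do not depend on $r$, and satisfy all their bounds with the weights $\m^-$.

\paragraph{Step 3: the signals.}
The exit terms on the short beams are not supported in $\omega$, and must be cancelled. We proceed by induction on $|\bd| \leq p_0$. Fix $\bd \neq 0$. For each short beam, side and harmonic $m > 0$, let $z$ be the sum of the exit data of the trees of degree $\bd$ constructed so far. Let $c$ be the relay with this side and this harmonic, of type $0$ if $d_2 = d_3 = 0$ and of type $1$ otherwise. Add the leaf $A^{-2} H$, of degree $\bd$, where $H$ is given by Lemma \ref{lem_conversion} for $-z$. It has the same charge as $z$. By induction, the charge of a tree is therefore a sum of $d_1$ charges in $\{\pm1, \pm3\}$ and of $d_2$ charges $\pm 4$. In particular $m \leq 4 p_0$, and the relay exists.

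Let $\epsilon$ bound the sizes of these data $z$. A new tree of degree $\bd$ consists of one new leaf and of pumps. By (\ref{eq_rule}), if it has an exit datum on a short beam, then it contains both pumps of $c$.
\begin{itemize}
\item The trees with these three leaves and one node cancel $z$, up to $R^C N^{-1/2} \epsilon$.
\item Those with these three leaves and two nodes have size $R^C N^{-5/2} N^{3/2} \epsilon$.
\item Those with more pumps have size $A^{1/2} \epsilon$, by the crude bound.
\end{itemize}
So the exit data of degree $\bd$ have been multiplied by at most $N^{-1/3}$. After $6 \mu$ repetitions, they are negligible. The total number of successive relabellings is bounded in terms of $d$ and $k$, so we can choose $\epsilon_0$ such that all the indices remain below $R^2$.

By induction on $|\bd|$, a leaf of degree $\bd \neq 0$ has size at most $A^{3 - 6|\bd|} \delta^{(d_1 + 3d_2 + 5d_3)/5}$. Indeed, a signal is at most $A^{-2} N^C$ times the initial exit data of its degree, and for $|\bd| \geq 2$ these come from trees with at least two leaves of nonzero degree. Hence
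\begin{equation}\label{eq_degree}
\text{the trees of degree } \bd \neq 0 \text{ have size at most } \delta^{0.18 d_1 + 0.58 d_2 + 0.98 d_3},
\end{equation}
and all trees have size at most $A^{1/2}$. A product of trees which is not retained in $\tilde{w}$ has $|\bd| > p_0$, or contains at least $p - p_0$ pumps. In both cases its size is at most $\delta^{b+1}$. Therefore
\begin{equation}\label{eq_series}
L \tilde{w} = Sr + \NL(\tilde{w}) + g + E, \qquad \Vert E \Vert_N \lesssim \delta^{b+1},
\end{equation}
on $\{|t - t_0| \leq \mathsf{T} - 1\}$, where $-g$ is the sum of the exit terms on the long beams.

\paragraph{Step 4: the force produced by the waves.}
We need sharp powers of $N$ for a few small trees. Call a node \emph{mixed} if the labels of its children involve at least two beams. Its source is then localized. By Lemmas \ref{lem_beam} and \ref{lem_several}, a node with nonzero output label gains $R^C N^{-1}$, and a further $N^{-1/2}$ if it is mixed. Note also that a tree with $l$ leaves has at least $(l-1)/2$ nodes. This is where we use that $f$ is cubic.

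\underline{Signals of degree two.}
Consider a tree with an exit datum on a short beam, and with two leaves of nonzero degree, each of degree $(1,0,0)$ or $(0,1,0)$. Let $n \leq 2$ of them be signals. The total charge is not zero, so they are not of opposite signs in the same relay. By (\ref{eq_rule}), there are at least $2n$ pumps. If there are more, the crude bound gains a positive power of $A$. If there are exactly $2n$, then no subtree has label $0$, there are at least $n+1$ nodes, and at least $n - 1$ of them are mixed. The gain is $N^{-(3n+1)/2}$, while the signals and their pumps lose $N^{3n/2}$. Thus the exit data of degrees $(2,0,0)$ and $(1,1,0)$ have respective sizes
\begin{equation}\label{eq_second}
R^C N^{-1/2} \delta^{2/5} \qquad \text{and} \qquad R^C N^{-1/2} \delta^{1/5} B.
\end{equation}

\underline{Trees of degree $(2,1,0)$ and label $0$.}
The charges of their leaves add up to zero. So the leaves of nonzero degree are either three leaves with charges $\pm(1, 3, -4)$ on one short beam, or two leaves with $|\bd| = 1$ and $|\bd| = 2$. The $n$ signals among them belong to different relays: the harmonics differ in the first case, and the types differ in the second. By (\ref{eq_rule}), the tree contains both pumps of each of these relays. If it contains more pumps, its size is at most $A^{1/2} \delta$.

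Let $G^\sharp$ be the sum of the sources at the roots of the remaining trees, which have exactly $2n$ pumps. We claim that
\begin{equation}\label{eq_force}
\Vert \partial_t^i (G^\sharp - F) \Vert_{H^{-d-1}} \lesssim \lambda^C D^{-1/2} \delta \, \m_i, \qquad i \geq 0.
\end{equation}

In such a tree, no proper subtree has label $0$. There are at least $n+1$ nodes, and at least $n$ of them are mixed, namely one relabelled at each of the $n$ relays. The source at the root is concentrated in a tube of cross-section $R^C N^{-(d-1)/2}$, and its $L^1(M)$ norm gains another factor $R^C N^{-1/2}$ if the root is mixed. The nodes thus compensate the loss $N^{3n/2}$, and this $L^1$ norm is at most
\[R^C N^{-(d-1)/2} \delta^{2/5} B = R^C \delta.\]
The same holds for $\partial_t^i$ of the source, with the factor $\m_i$. We gain $N^{-1/2}$ in the case of two leaves, by (\ref{eq_second}). In the case of three leaves, we also gain $N^{-1/2}$, unless there are exactly $n+1$ nodes, all with three children, and exactly $n$ of them are mixed. The trees with such a gain are acceptable in (\ref{eq_force}).

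Consider a remaining tree. Its only non-mixed node has three children carried by the same beam. This cannot be a long beam of a relay $c$, since only one leaf and the output of the node relabelled at $c$ are available there. So it is the short beam. Every leaf on a long beam has thus a mixed parent, which by (N2) is the node of its own relay. Hence the $n$ mixed nodes are those of Lemma \ref{lem_conversion}, and the root is the product of three waves on the short beam.

By Step 3 and Lemma \ref{lem_conversion}, the converted waves cancel $Z_m$ beyond its two relays, and vanish between them. Up to acceptable errors, $G^\sharp$ is therefore the sum over the short beams of
\begin{equation}\label{eq_cubic}
12 \kappa \, \mathbf{1}_{J}(s) \Re \big( Z_1 Z_3 \overline{Z_4} \big),
\end{equation}
where $J$ is an interval containing $[-4\tau, 4\tau]$, on which $\psi_\pm = 0$.

\underline{Computation of (\ref{eq_cubic}).}
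Let $Y(s)$ solve $Y' = \Gamma Y$ with $Y(0) = \mathrm{Id}$. In the variable $\mathsf{x} = Y^{-1} x'$, and after removing the factor $(\det Y)^{-1/2}$, the operator $U(s,0)$ is the Fourier multiplier $\exp( i \xi \cdot \mathsf{B}(s) \xi / 2\nu )$, where $\mathsf{B}(s) = \int_0^s (Y^{\mathsf{t}} Y)^{-1}$. Set $\sigma = \mathsf{B}_{11}$. Then $\sigma$ is increasing, $\sigma'(0) = 1$ and $|\sigma| \leq 1$. For the harmonic $m$, the profile $E_n \chi(\sqrt{N} x'/R)$ becomes
\[(\det Y)^{-1/2} \, e^{i \eta_n \sqrt{N} \mathsf{x}_1} \, e^{i \eta_n^2 \sigma / 2m} \, \big( \chi + O(\sqrt{D}/R) \big) \big( \sqrt{N} \mathsf{x} / R \big),\]
where the error is measured in the Schwartz space.

Test (\ref{eq_cubic}) against a function $\varphi$ with $\Vert \varphi \Vert_{C^1} \leq 1$. If $n \neq n'$, then $|\eta_n - \eta_{n'}| \gtrsim D^{-1/2}$, and an integration by parts in $\mathsf{x}_1$ gains $\sqrt{D}/R$. In the diagonal terms, the phase is $\eta_n^2 \sigma (\frac{1}{6} - \frac{1}{8}) = n \sigma$. They add up to the Fej\'er kernel $\mathcal{F}_D(\sigma) = \sum c_n \cos n\sigma$. Up to an error $D^3 R^{-1} |Q_j| \lambda^C \delta$, we obtain
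\[\frac{|Q_j|}{2\pi} \int_J \mathcal{F}_D(\sigma(s)) \, (\det Y(s))^{-1/2} F(t - s, x_j) \, \varphi(\gamma(s)) \, \mathrm{d}s = |Q_j| \Big( F(t, x_j) \varphi(x_j) + O\big( \lambda^C D^{-1/2} \delta \big) \Big).\]
The sum over $j$ is a Riemann sum for $\int F \varphi$, with error $O(\lambda^C D^{-1} \delta)$. The same computation applies to $\partial_t^i F$, with the factor $\m_i$. Since $H^{d+1} \subset C^1$, this proves (\ref{eq_force}).

\paragraph{Step 5: conclusion.}
Let $\chi_0(t)$ be equal to $1$ for $|t - t_0| \leq \mathsf{T} - 2$ and supported in $|t - t_0| < \mathsf{T} - 1$. Set $w = h + \chi_0 (\tilde{w} - h)$. By (\ref{eq_series}),
\[L w - \NL(w) = Sr + g + \chi_0 E + \mathcal{C}, \qquad \mathcal{C} = [\square, \chi_0] (\tilde{w} - h) + \chi_0 \NL(\tilde{w}) - \NL(w).\]
The function $\mathcal{C}$ vanishes where $\chi_0 = 1$, and equals $-\NL(h)$ for $|t - t_0| \geq \mathsf{T} - 1$.

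In the remaining zone $\mathsf{T} - 2 \leq |t - t_0| \leq \mathsf{T} - 1$, there is no tube. So only the trees of label $0$ are present, and each of them, other than $h$, solves $La = G$ where $G$ is zero or a product of smaller trees of label $0$. By Lemma \ref{lem_linear}-\emph{(iii)} and induction, the crude bound holds for them in the classes $\cI$, and in the classes $\cI^-$ if they are unmodulated. On this zone, write $\tilde{w} - h = \bar{w} + w^\flat$, where $\bar{w} \in \cI^-(A^{1/2})$ is the sum of the unmodulated trees. The function $w^\flat$ consists of the following parts.
\begin{itemize}
\item The function $\cS(G^\sharp - F)$, which is in $\cI(\lambda^C D^{-1/2} \delta)$, by (\ref{eq_force}) and Lemma \ref{lem_linear}-\emph{(ii)} and \emph{(iii)}.
\item The trees of degree $(2,1,0)$ with additional pumps, and those of degree $(0,0,1)$ with at least one pump. They are in $\cI(A^{1/2} \delta)$.
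\item The trees of other degrees. The degrees $(0,1,0)$ and $(1,1,0)$ have nonzero charge and do not occur. The others are in $\cI(\delta^{1.1})$, by (\ref{eq_degree}).
\end{itemize}

Let $\mathcal{C}^-$ be obtained from $\mathcal{C}$ by replacing $h$ by $0$ and $\tilde{w}$ by $\bar{w}$. Then $\mathcal{C}^- \in \cI^-(\lambda^2 A^{1/2})$. Each monomial of $\mathcal{C} - \mathcal{C}^-$ contains $w^\flat$, $\partial_t w^\flat$, $h^2$ or $h \bar{w}$, so $\mathcal{C} - \mathcal{C}^- \in \cI(\lambda^C D^{-1/2} \delta)$. Set
\[r^- = -\mathcal{C}^-, \qquad r^0 = \mathcal{C}^- - \mathcal{C}, \qquad r^+ = r - Sr - \chi_0 E + f(v + w) - f(v) - f(\bu + w) + f(\bu).\]
Then (\ref{eq_step}) holds. The bound on $r^-$ in (\ref{eq_errors}) follows from $\lambda^2 A^{1/2} \leq \delta^{1/750}$ and $b \geq 1000$. The bound on $r^0$ holds if $C_1$ is large. The bound on $r^+$ follows from (\ref{eq_tails}) and (\ref{eq_series}). All trees have size at most $A^{1/2}$, and $w = h$ on $\mathcal{Y}_{3-i}$, which gives (\ref{eq_small}). The network does not depend on $(v,r)$, and $w$ is obtained from $(Sv, Sr)$ by finitely many continuous operations. This gives the continuity.

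Finally, assume that $v = 0$. Then $\bu = 0$, and all nodes have three children. Define the parity of a label by counting each short beam and each pump beam as odd, and each signal beam with the parity of its harmonic. Then every $\mathbf{r}_c$ is even. By induction on the degree, all nonzero unmodulated leaves and trees are odd: the unmodulated exit data have odd harmonics, and so do the signals which cancel them. Hence no unmodulated tree has label $0$, so $\bar{w} = 0$ and $r^- = 0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Set $s = K + d + 2$ and $\lambda_n = \lambda_0^{b^n}$. Take $\lambda_0$ so large that Proposition \ref{prop_step} applies to each $\lambda_n$, and that $\sum_{n \geq 1} \lambda_n^{-1} \leq \min(1, \epsilon)$.

We first turn the data into a source. On $[-1, 0]$, let $u_*$ be the solution of $\square u = f(u)$ with state $V_0$ at time $0$, multiplied by a cutoff equal to $1$ near $0$ and to $0$ near $-1$. Define $u_*$ on $[T, T+1]$ in the same way from $V_1$. Set $r_* = \square u_* - f(u_*)$ on these intervals, and $r_* = 0$ on $[0,T]$. If $\delta_0$ is small, then $u_*$ exists and $\Vert r_* \Vert_{\lambda_1} \leq \frac{1}{4} \lambda_1^{-\mu}$.

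Let $\mathcal{B}$ be the set of sequences $(r_n)_{n \geq 1}$ such that $\Vert r_n \Vert_{\lambda_n} \leq \lambda_n^{-\mu}$. It is convex, and compact for the product of the uniform topologies. Given $(r_n) \in \mathcal{B}$, define $w_n, g_n, r_n^-, r_n^0, r_n^+$ inductively, by applying Proposition \ref{prop_step} with
\[\lambda = \lambda_n, \qquad i \equiv n \bmod 2, \qquad v = \sum_{l < n} w_l, \qquad r = r_n.\]
The assumptions on $v$ follow from (\ref{eq_small}). Indeed, $\Vert w_l \Vert_{\lambda_{l+1}} \leq \lambda_l^{-1}$ for all $l$, and $\Vert w_{n-1} \Vert_{\lambda_{n-1}, \mathcal{Y}_i} \leq \lambda_{n-1}^{-1}$ because step $n-1$ uses the other window. Note that $r_1^- = 0$.

Set $r_0^+ = r_*$. By (\ref{eq_errors}), the map
\[(r_n)_{n \geq 1} \longmapsto \big( r_{n+1}^- + r_n^0 + r_{n-1}^+ \big)_{n \geq 1}\]
sends $\mathcal{B}$ into itself. It is continuous, since each component depends continuously on finitely many $r_l$. By the Schauder--Tychonoff theorem, it has a fixed point. For this fixed point, summing (\ref{eq_step}) gives
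\[\square \Big( \sum_{l \leq n} w_l \Big) - f \Big( \sum_{l \leq n} w_l \Big) = \sum_{l \leq n} g_l + r_* + r_{n+1}^- - r_n^+.\]
By (\ref{eq_small}), the series $u = \sum w_l$ and $g = \sum g_l$ converge in $C^{k+2}$ and $C^k$, and $\Vert g \Vert_{C^k} \leq \epsilon$. In the limit,
\[\square u = f(u) + g + r_*, \qquad u[-1] = u[T+1] = 0.\]
As $g$ is supported in $(0,T) \times \omega$, uniqueness for the Cauchy problem gives $u = u_*$ on $[-1,0]$ and on $[T, T+1]$. Hence $u[0] = V_0$ and $u[T] = V_1$, and $u$ solves (\ref{eq_main}).
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop_negative}}

Equip $\mathcal{H}^1$ with the scalar product of the linear energy. Gaussian beams \cite{Ralston} along the given geodesic provide solutions $v_n$ of $\square v_n + \beta v_n = 0$, of unit energy, such that $v_n[t] \rightharpoonup 0$ for each $t$, and
\[\Vert v_n[0] \Vert_{\mathcal{H}^s} \lesssim n^{s-1}, \qquad \Vert \partial_t v_n \Vert_{L^\infty((0,T), L^2(\omega))} \lesssim n^{-s}.\]
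If $u$ solves (\ref{eq_main}) and $u[T] = 0$, then
\begin{equation}\label{eq_pairing}
\langle u[0], v_n[0] \rangle_{\mathcal{H}^1} = - \int_0^T \int_M (g + \kappa u^3) \, \partial_t v_n.
\end{equation}
Let $\mathcal{N}_j$ be the set of states which can be driven to zero by a control of norm at most $j$. It suffices to show that $\mathcal{N}_j$ is dense in no ball.

If $\kappa = 0$, the right-hand side of (\ref{eq_pairing}) is $O(n^{-s})$, uniformly on $\mathcal{N}_j$, and thus on its closure. This cannot hold both at the center of a ball of $\mathcal{H}^s$ and at its translates by small multiples of $n^{1-s} v_n[0]$. This proves \emph{(i)}.

In case \emph{(ii)}, consider the solutions issued from a bounded part of $\mathcal{N}_j$. They are bounded in the energy space, and hence in $L^4 L^{12}$, by the Strichartz estimates (see \cite{Perrin}). They are relatively compact in $C^0 L^2$, and so in $L^3 L^6$ by interpolation. Thus $u^3$ stays in a compact subset of $L^1 L^2$, and the right-hand side of (\ref{eq_pairing}) tends to zero uniformly. We conclude as above, with $s = 1$. \qed

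\begin{thebibliography}{99}
\small
\bibitem{AS} A. Agrachev, A. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, \emph{J. Math. Fluid Mech.} 7 (2005).
\bibitem{BLR} C. Bardos, G. Lebeau, J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, \emph{SIAM J. Control Optim.} 30 (1992).
\bibitem{Beals} M. Beals, Self-spreading and strength of singularities for solutions to semilinear wave equations, \emph{Ann. of Math.} 118 (1983).
\bibitem{BDP} R. Buffe, A. Duca, H. Parada, Saturation on compact manifolds via Stone--Weierstrass type theorem, and forced nonlinear PDEs, arXiv:2610.29914.
\bibitem{Coron} J.-M. Coron, \emph{Control and Nonlinearity}, American Mathematical Society, 2007.
\bibitem{DL} B. Dehman, G. Lebeau, Analysis of the HUM control operator and exact controllability for semilinear waves in uniform time, \emph{SIAM J. Control Optim.} 48 (2009).
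\bibitem{DLZ} B. Dehman, G. Lebeau, E. Zuazua, Stabilization and control for the subcritical semilinear wave equation, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 36 (2003).
\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi, Dissipative continuous Euler flows, \emph{Invent. Math.} 193 (2013).
\bibitem{FO} A. Feizmohammadi, L. Oksanen, Recovery of zeroth order coefficients in non-linear wave equations, \emph{J. Inst. Math. Jussieu} 21 (2022).
\bibitem{JMR} J.-L. Joly, G. M\'etivier, J. Rauch, Coherent and focusing multidimensional nonlinear geometric optics, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 28 (1995).
\bibitem{JL13} R. Joly, C. Laurent, Stabilization for the semilinear wave equation with geometric control condition, \emph{Anal. PDE} 6 (2013).
\bibitem{JL20} R. Joly, C. Laurent, Decay of semilinear damped wave equations: cases without geometric control condition, \emph{Ann. H. Lebesgue} 3 (2020).
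\bibitem{KLU} Y. Kurylev, M. Lassas, G. Uhlmann, Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations, \emph{Invent. Math.} 212 (2018).
\bibitem{LLeautaud} C. Laurent, M. L\'eautaud, Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves, \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem{LLoyola} C. Laurent, C. Loyola, Global propagation of analyticity and unique continuation for semilinear conservative PDEs, arXiv:2602.11240.
\bibitem{LLZ} Z. Liao, Q. L\"u, X. Zhang, Observability of wave equations with time- and space-dependent potentials: a counterexample under GCC and a positive criterion on the disk, arXiv:2610.25327.
\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954).
\bibitem{Perrin} T. Perrin, Local controllability around a regular solution and null-controllability of scattering solutions for semilinear wave equations, arXiv preprint (2023), accepted in \emph{J. Differential Equations}.
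\bibitem{QZ} P. Qu, M. Zhang, Sharp non-uniqueness of weak solutions to the semilinear wave equation, arXiv:2609.15442.
\bibitem{Ralston} J. Ralston, Gaussian beams and the propagation of singularities, in \emph{Studies in Partial Differential Equations}, MAA Stud. Math. 23 (1982).
\bibitem{Zuazua} E. Zuazua, Exact controllability for the semilinear wave equation, \emph{J. Math. Pures Appl.} 69 (1990).
\end{thebibliography}

\end{document}
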